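\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{xcolor}
\usepackage{hyperref}
\usepackage[noabbrev,capitalise,nameinlink]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Int}{int}
\newcommand{\dfn}[1]{\textcolor{purple}{\emph{#1}}}

\begin{document}

\title{Recurrence of Billiard Walks Among Frozen Random Mirrors}
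\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Scatter two-sided flat mirrors, called needles, in the plane according to a Poisson process, with bounded lengths and uniformly random orientations. We prove that at every density the resulting billiard flow is almost surely recurrent, and that a ray of light travels an expected distance $O(\sqrt t)$ by time $t$. Recurrence persists when the needles, however sparse, are added to a wide class of other tables, with flat or curved walls. For example, the walls may be an arbitrary set of edges of the alcoves of an affine Weyl group of rank $2$. The displacement bound persists whenever the law of the walls is periodic. Both results follow from one estimate of Nash-Williams type: the expected flux of light across an annulus with radii $a$ and $b$ is $O(1/\log(b/a))$. The proof uses no hyperbolicity, no mixing, and no low-density limit.
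\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Frozen Billiard Walks}
Defant, Jiradilok, and Mossel \cite{DJM} introduced the \emph{random billiard walk}, a beam of light that moves through the Coxeter arrangement of an affine Weyl group and tosses a coin at every wall to decide whether to pass or to reflect. For rational directions, they proved that the position of the beam is asymptotically Gaussian on the scale $\sqrt t$ and that the walk is recurrent exactly in ranks $1$ and $2$. Carpenter \cite{Carpenter} proved an invariance principle for all directions.

In that model, a wall that acts as a mirror at one visit may act as a window at the next. Real mirrors stay where they are. It is therefore natural to \emph{freeze} the randomness: choose the mirrors once, and then let the light move deterministically. A frozen trajectory remembers every mirror that it has met. Moreover, flat mirrors do not separate nearby rays exponentially, so the usual substitute for independence in billiards is absent. We ask whether recurrence and the scale $\sqrt t$ survive.

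\subsection{Poisson Mirrors}\label{subsec:model}
The basic continuum model of frozen flat mirrors is due to Harris \cite{Harris}; see also \cite[Section~3.3]{Grimmett}. We consider its isotropic version. Identify directions with unit vectors and with angles. The \dfn{needle} with \dfn{tip} $x\in\RR^2$, direction $u$, and length $\ell$ is the segment $x+[0,\ell]u$. Fix a probability measure $\nu$ on $(0,1]$, and consider the measure
\[\sigma=\dd x\,\dd u\,\nu(\dd\ell)\]
on needles. For $\lambda>0$, let $\NN$ be a Poisson process with intensity $\lambda\sigma$. Needles may cross, and they reflect on both sides. Centering the needles at the Poisson points would give the same law, and any bounded length distribution can be reduced to ours by scaling.

We allow other mirrors as well. A \dfn{mirror} is a compact embedded arc of a regular real-analytic curve. A \dfn{scaffold} is a random collection $\Sc$ of mirrors such that
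\begin{itemize}
\item each bounded set meets finitely many mirrors, and the total length of mirrors inside it has finite expectation;
\item the law of $\Sc$ is invariant under translation by some rank-$2$ lattice $\Lambda\subset\RR^2$;
\item there is an $L$ such that the subcollections of $\Sc$ meeting any two sets at distance greater than $L$ are independent.
\end{itemize}
Let $\WW$ be an arbitrary subcollection of $\Sc$, deterministic or random, and call its members \dfn{walls}. We assume only that $(\Sc,\WW)$ is independent of $\NN$. Light moves at unit speed and reflects off of the mirrors in $\WW\cup\NN$.

\begin{example}\label{exam:tables}
Taking $\WW=\emptyset$ gives Harris's model. The edges of the alcoves of $\widetilde A_2$, $\widetilde C_2$, or $\widetilde G_2$ form a deterministic scaffold. Making each edge a wall independently with probability $1-p$ gives the frozen version of the random billiard walk, with the needles playing the role of impurities. One could equally let an adversary choose the edges. Further scaffolds are given by the boundaries of congruent discs, squares, or stadia placed at the points of a Poisson process or of a lattice.
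\end{example}

\subsection{Main Results}
Let $C_a$ be the circle of radius $a$ about the origin. For $a<b$, let $\Phi(a,b)$ be the flux of the rays that leave $C_a$ in an outward direction and reach $C_b$ before returning to $C_a$. Here, \emph{flux} refers to the usual invariant measure of billiard theory, which we recall in \cref{sec:preliminaries}. In the absence of mirrors, $\Phi(a,b)=4\pi a$. Our main theorem says that, once needles are present, light crosses an annulus no more easily than electric current crosses a uniform conductor.

\begin{theorem}\label{thm:flux}
There is a constant $C$, depending only on $\lambda$, $\nu$, and the law of $\Sc$, such that
\[\EE[\Phi(a,b)]\leq\frac{C}{\log(b/a)}\]
whenever $a\geq1$ and $b\geq 2a$.
\end{theorem}

A \dfn{state} is a pair consisting of a position and a direction. We call the billiard flow \dfn{recurrent} if, for every measurable set $B$ of states, almost every state in $B$ returns to $B$ at arbitrarily large times.

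\begin{corollary}\label{cor:recurrent}
For every $\lambda>0$ and every choice of walls, the billiard flow is almost surely recurrent.
\end{corollary}

Let $X_t$ denote the position of the ray at time $t$, and let $M_t=\max_{0\leq s\leq t}|X_s-X_0|$.

\begin{corollary}\label{cor:diffusive}
Suppose that the law of $\WW$ is $\Lambda$-invariant. Independently of the mirrors, choose $X_0$ uniformly in a fundamental parallelogram of $\Lambda$, and choose the initial direction uniformly. There is a constant $C$ such that
\[\PP[M_t\geq r]\leq \frac{Ct}{r^2}\qquad\text{for all $t\geq1$ and $r>0$.}\]
Consequently, $\EE[M_t^k]=O(t^{k/2})$ for $0<k<2$, and $\EE[M_t^2]=O(t\log t)$.
\end{corollary}

When there are no walls, the initial state can be fixed.

\begin{corollary}\label{cor:Harris}
In Harris's model with uniform orientations and any density, shine a ray from the origin in any fixed direction. Almost surely, the ray returns to every neighborhood of its initial state at arbitrarily large times. The bounds of \cref{cor:diffusive} hold for this ray.
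\end{corollary}

\begin{remark}
\cref{thm:flux,cor:recurrent,cor:diffusive} also cover Poisson needles whose orientation law dominates a positive multiple of the uniform law, since the remaining needles can be placed in the scaffold. Some needles are necessary: \cref{thm:flux} fails for the empty table, and the periodic wind-tree model has displacement $t^{2/3+o(1)}$ \cite{DHL}.
\end{remark}

\begin{remark}
All of our estimates are upper bounds on transport. We do not prove a matching lower bound or a central limit theorem, and we do not treat the case $\lambda=0$.
\end{remark}

\subsection{Related Previous Work}
Harris \cite{Harris} proved that when the needles make rational angles, almost every ray from the origin is unbounded provided that the needles do not enclose the origin. Grimmett \cite[Section~3.3]{Grimmett} asks whether such rays are diffusive, and he singles out uniform orientations as a case in which even unboundedness is a problem. We know of no earlier recurrence theorem or diffusive bound for isotropic needles in the regime where they fail to enclose the light.

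Lenci \cite{Lenci} conjectured that planar finite-horizon Lorentz gases with independent random scatterers are almost surely recurrent. Recurrence is known to be typical in the sense of Baire category for Lorentz gases \cite{Lenci} and for wind-tree models \cite{Troubetzkoy}. It also holds for random Lorentz tubes \cite{CLS} and for the periodic wind-tree model \cite{AH}. See \cite{CL,DL} for recent accounts of aperiodic gases. \cref{cor:recurrent} proves a statement of the conjectured kind for tables that contain needles. Invariance principles for random Lorentz gases have been proved when the density tends to zero as time grows \cite{LT}; our density is fixed.

Our proof compares the flux across an annulus with the flux across a slightly thicker one and arrives at a Riccati inequality. Adding one layer at a time is the method of invariant embedding from radiative transfer \cite{Chandrasekhar}. Related recursions appear in the theory of disordered wires \cite{MPK} and in the hierarchical mirror model of Lefevere and Tasaki \cite{LeT}. In those settings, randomization between layers is part of the model, whereas we must extract it from the mirrors. We sum over layers by the length--area argument familiar from Nash-Williams's recurrence criterion \cite{NW}.

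\subsection{Outline}
The idea is as follows. Suppose that rays of total flux $\alpha$, emitted from $C_a$, enter a polygon for the first time. They know nothing about the needles inside it. With positive probability, those needles send one such ray out along the reverse of another, and then it retraces the second ray all the way to $C_a$. The expected flux that is turned back is therefore at least a constant times $\alpha^2$. We need this for \emph{every} set of entering rays, since we have no control over how the light arrives. The difficult rays are those that barely clip the polygon or meet a wall as soon as they enter.

\cref{sec:preliminaries} collects facts about flux. \cref{sec:cages} constructs polygons, called cages, that can turn back all entering rays. \cref{sec:placing} finds cages nearly everywhere in the random table. \cref{sec:flux} proves the main results, and \cref{sec:conclusion} lists open problems.

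\section{Preliminaries}\label{sec:preliminaries}

\subsection{Billiard Flows and Flux}
A point $x$ on a mirror is \dfn{ordinary} if all mirrors through $x$ coincide near $x$ with one open arc that either is straight or has nowhere vanishing curvature. By analyticity, a finite collection of mirrors has only finitely many points that are not ordinary. We use the following standard facts about billiards; see \cite[Chapter~6]{CFS}. The flow is defined for all times outside a null set of states, and it preserves the volume $\dd x\,\dd v$. We discard null sets without comment.

A \dfn{lane} of a piecewise smooth curve is a state $(x,v)$ such that $x$ is a smooth point of the curve and $v$ is transversal to it. The \dfn{flux} is the measure
\[\mu=|\langle v,n\rangle|\,\dd s\,\dd v\]
on lanes, where $s$ is arc length and $n$ is the unit normal. It is preserved by the \dfn{reversal} $(x,v)\mapsto(x,-v)$. Given finitely many curves, the map that follows a lane to the next lane of one of these curves is injective and preserves flux. The volume is locally the product of flux and time. Hence, a set of lanes of flux $\alpha$ sweeps out volume at most $\alpha t$ in time $t$, and almost every ray that enters a bounded region leaves it.

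Let $e(\theta)=(\cos\theta,\sin\theta)$ and $n(\theta)=e(\theta+\pi/2)$. We give the oriented line $\{x:\langle x,n(\theta)\rangle=\xi\}$ with direction $\theta$ the coordinates $(\theta,\xi)$. If lanes are identified with the lines that they span, then $\mu=\dd\theta\,\dd\xi$.

\subsection{Other Notation}
A \dfn{polygon} is a compact region $K$ bounded by a simple closed polygonal curve. A vertex is \dfn{convex} if its interior angle is less than $\pi$. The \dfn{inner side} of an edge is the side of its line on which $K$ lies near the midpoint of the edge. By a \dfn{lane of $K$}, we mean a lane of $\partial K$ that points to the inner side of its edge.

In the presence of any mirrors, the ray along a lane $\mathsf a$ of $K$ eventually returns to $\partial K$. Let $J\mathsf a$ be the reversal of its state at the first return. The \dfn{scattering map} $J$ is a flux-preserving involution on the lanes of $K$. In particular,
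\[\mu(A\cap JA)=\mu\{\mathsf a\in A:J\mathsf a\in A\}.\]
We write $c$ and $C$ for positive constants whose values may change, and we write $x_+=\max\{x,0\}$.

\section{Cages}\label{sec:cages}

This section is deterministic. Fix a finite collection $\MM$ of mirrors.

\subsection{Constructing Cages}
A polygon $K$ is a \dfn{cage} for $\MM$ if it has the following two properties.
\begin{itemize}
\item[(C1)] Every point of $\partial K$ that lies on a mirror is an ordinary point and a vertex of $K$. The mirror divides the interior angle there into two angles, each in $(\pi/2,\pi)$.
\item[(C2)] For each $y\in\partial K$, there is a closed arc $I_y$ of directions, of length greater than $\pi/2$, such that every $u\in I_y$ points strictly to the inner side of each edge containing $y$ and satisfies $y+(0,2]u\subset\Int K$.
\end{itemize}
A cage for $\MM$ is a cage for every subcollection of $\MM$, and its convex vertices lie on no mirror.

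Near a point $y\in\partial K$, the polygon is a half-plane or the union or intersection of two half-planes, and the directions in $I_y$ point strictly into each of them. Away from $y$, the segments in (C2) lie in a compact subset of $\Int K$. Therefore,
\begin{equation}\label{eq:cone}
y'+(0,1]u\subset\Int K\quad\text{for all $u\in I_y$ and all $y'\in K$ sufficiently close to $y$.}
\end{equation}
For the same reasons, $I_y$ serves in (C2) for all boundary points near $y$, even after the vertices are moved slightly. Since $\partial K$ is compact, a cage remains a cage when its convex vertices are moved by sufficiently small amounts.

Let us call a circle of radius $\rho\geq100$ \dfn{good} if it meets the mirrors only at ordinary points and only at angles whose sine exceeds $2/\rho$.

\begin{lemma}\label{lem:existence}
If the circle of radius $\rho$ about $z$ is good, then there is a cage that contains the disc of radius $\rho-1$ about $z$ and lies in the disc of radius $\rho+1$ about $z$.
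\end{lemma}

\begin{proof}
Define $\theta_0\in(0,\pi/8)$ by $2\rho\sin\theta_0=3$. A chord that makes an angle in $[\theta_0,\pi-\theta_0]$ with the circle has length at least $3$. Let $P$ be an inscribed convex polygon with no vertex on a mirror. If its edges are short enough, then $P$ satisfies (C2) with $I_y=[\theta_0,\pi-\theta_0]$, where angles are measured from an edge through $y$. Moreover, $\partial P$ then meets the mirrors at finitely many points, all ordinary, at angles in $(\theta_0,\pi-\theta_0)$. We modify $P$ near each of these crossing points.

Let $x$ be a crossing point. Choose coordinates in which the edge through $x$ is horizontal, $P$ lies above it, and the mirror enters $P$ in a direction $\beta\in(\theta_0,\pi/2]$. Choose $0<\eta<\min\{\theta_0,\beta-\theta_0\}$. For small $t>0$, replace the part of the edge within distance $\sqrt t$ of $x$ by the path with vertices
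\[x-(\sqrt t,0),\qquad x+t\,e(\beta+\tfrac\pi2+\eta),\qquad x,\qquad x+t\,e(\beta-\tfrac\pi2-\eta),\qquad x+(\sqrt t,0).\]
This path avoids a fixed double cone around the tangent line of the mirror at $x$. For small $t$, it therefore meets the mirrors only at $x$, where both angles equal $\pi/2+\eta$. Thus, the resulting polygon $K$ satisfies (C1).

For small $t$, the new path is the graph of a function whose edges have inclinations in $[\beta-\pi/2-\eta,\eta]$. Every direction in $(\eta,\beta+\pi/2-\eta)$ points strictly above all of these edges. Since $\eta<\theta_0<\beta-\eta$, the intersection of this arc with $[\theta_0,\pi-\theta_0]$ contains a closed arc $I$ of length greater than $\pi/2$. Fix a small $r>0$, independent of $t$, such that $K$ is the region above a graph within distance $2r$ of $x$. Let $y\in\partial K$ be within distance $r$ of $x$, and let $u\in I$. Then $y+su\in\Int K$ for $0<s\leq r$. For $r\leq s\leq2$ and small $t$, the points $y+su$ lie in a fixed compact subset of $\Int P$, and hence in $\Int K$. This gives (C2) near the crossing points.

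Finally, consider the points $y\in\partial P$ at distance at least $r$ from all crossing points. The segments $y+[0,2]u$ with $u\in I_y$ fill a compact set that contains no crossing point. For small $t$, they miss all of the modifications, so (C2) still holds at these points.
\end{proof}

\subsection{Corner Reflectors}
Two perpendicular mirrors send a ray back parallel to itself. By perturbing them, we can send it back along any nearby line.

Fix a point $q_0$ and directions $u_1<v<u_2$ with $u_2=u_1+\pi/2$. Let $s>0$ satisfy $\nu((3s,1])>0$. For $\gamma>0$, let $\mathcal C_\gamma$ be the set of pairs of needles of length greater than $3s$ such that
\begin{itemize}
\item they cross at a point $q$ with $|q-q_0|<\gamma$;
\item their directions are $\varphi$ and $\varphi+\pi/2+\varepsilon$, where $|\varphi-u_1|<\gamma$ and $|\varepsilon|<\gamma$;
\item the distances $s_1,s_2$ from their tips to $q$ lie in $(s,2s)$.
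\end{itemize}

\begin{lemma}\label{lem:corner}
For every sufficiently small $\gamma$, there are a constant $c>0$ and a neighborhood $V$ of the oriented line through $q_0$ with direction $v$ such that the following holds for each $l\in V$. Almost every pair in $\mathcal C_\gamma$ reflects the ray arriving along $l$ exactly twice, both times within distance $s$ of $q_0$. The image of $(\sigma\otimes\sigma)|_{\mathcal C_\gamma}$ under the map that sends a pair to the reverse of the outgoing line dominates $c\mu|_V$.
\end{lemma}

\begin{proof}
If $\gamma$ and $V$ are small, then the ray arrives inside the wedge bounded by the two short segments from the tips to $q$, and its direction is bounded away from the directions of the needles. Unless it hits $q$, it strikes one segment, then the other, and then leaves. The product of the two reflections is a rotation about $q$ by $\pi\pm2\varepsilon$, where the sign depends only on the side of $l$ on which $q$ lies. If $l=(\theta,\xi)$, then the reverse $(\theta',\xi')$ of the outgoing line is given by
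\[\theta'=\theta\pm2\varepsilon,\qquad \xi'=-\xi+\langle q,n(\theta)+n(\theta')\rangle.\]
In the coordinates above, $\sigma\otimes\sigma$ is the product of $\cos\varepsilon\,\dd q\,\dd\varepsilon\,\dd\varphi\,\dd s_1\,\dd s_2$ with $\nu\otimes\nu$. Take $q_0$ as the origin, and choose $q$ and $\varepsilon$ uniformly in their ranges. Then $\theta'$ is uniform in $(\theta-2\gamma,\theta+2\gamma)$ and independent of $q$. Given $\theta'$, the density of $\xi'$ is bounded below on $(-\xi-\gamma,-\xi+\gamma)$. Hence, we can take $V=\{(\theta,\xi):|\theta-v|<\gamma/2,\ |\xi|<\gamma/2\}$.
\end{proof}

\subsection{Scattering by a Cage}
Let $K$ be a cage for $\MM$. Let $\sigma_K$ be the restriction of $\sigma$ to the needles contained in $K$. For a convex vertex $y$, let $\sigma_{K,y}$ be the measure $\dd u\,\nu(\dd\ell)$ on the needles that have tip $y$ and are contained in $K$. Define a finite measure on triples of needles by
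\[m_K=\Big(\sigma_K+\sum_{y\text{ convex}}\sigma_{K,y}\Big)\otimes\sigma_K\otimes\sigma_K.\]
The needles pinned at vertices will catch the rays that barely clip $K$. For a triple $\nn$, let $J_\nn$ be the scattering map of $K$ in the presence of $\MM$ and $\nn$.

\begin{proposition}\label{prop:cage}
There is a constant $\kappa>0$, depending on $K$, $\MM$, and $\nu$, such that
\begin{equation}\label{eq:cage}
\int\mu(A\cap J_\nn A)\,m_K(\dd\nn)\geq\kappa\,\mu(A)^2
\end{equation}
for every measurable set $A$ of lanes of $K$.
\end{proposition}

\begin{proof}
The lanes on an edge $E$ lie in the compact set of pairs $(x,v)$ such that $x\in E$ and $v$ points weakly to the inner side of $E$. It suffices to show that each such pair has a neighborhood $U$ in this set such that \eqref{eq:cage} holds, with some positive constant, for all sets $A\subseteq U$. Indeed, finitely many such neighborhoods cover all lanes. Any $A$ is then a disjoint union of sets $A_1,\ldots,A_k$, one in each neighborhood, and we have $\mu(A\cap J_\nn A)\geq\sum_i\mu(A_i\cap J_\nn A_i)$ and $\sum_i\mu(A_i)^2\geq\mu(A)^2/k$.

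Fix $E$ and $(x,v)$. By a \emph{nearby ray}, we mean a ray that enters $K$ along a lane on $E$ close to $(x,v)$.

\smallskip\noindent
\emph{Step 1: The limit of the nearby rays.} If $v$ is transversal to $E$, let $y=x$. Otherwise, let $y$ be the endpoint of $E$ toward which $v$ points. The nearby rays get close to $y$ without meeting a mirror or leaving $K$. Measure directions by their angle from $E$, increasing toward the inner side; if $y$ is an endpoint of $E$, let angle $0$ point from $y$ into $E$. Then $v\in(0,\pi]$, and the arc $I=I_y$ lies in $(0,\pi)$. There are four cases.
\begin{itemize}
\item[(i)] The point $y$ is a convex vertex whose interior angle is at most $v$. These rays are about to leave $K$, or to run along its boundary, and we will intercept them at $y$.
\item[(ii)] The point $y$ lies on no mirror, and (i) does not hold. Then $v$ points from $y$ into $\Int K$, and the nearby rays converge to a straight continuation in direction $v$.
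\item[(iii)] The point $y$ lies on a mirror, which enters $K$ in a direction $\beta\neq v$. By (C1), we have $\beta\in(\pi/2,\pi)$. If $v<\beta$, then the limit continues from $y$ in direction $v$. If $v>\beta$, then the nearby rays reflect once near $y$, and the limit continues in direction $2\beta-v\in(0,\beta)$. Either way, it enters $\Int K$ and leaves the mirror.
\item[(iv)] The point $y$ lies on a mirror, which enters $K$ in the direction $\beta=v$. If the mirror is straight or bends toward larger angles, then a nearby ray has at most one reflection near $y$, which is nearly grazing. The limit continues straight in direction $v$. If the mirror bends toward smaller angles, then the nearby rays glide along it. Their successive angles with the mirror satisfy $\theta_{j+1}=\theta_j+O(\theta_j^2)$, and their successive impacts are a distance comparable to $\theta_j$ apart. The angle thus changes by a bounded factor along a short arc, so the rays converge to the mirror in both position and direction.
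\end{itemize}
In case (i), set $y_1=y$ and $v_1=v$. In the other cases, stop the limit path at a point $y_1\in\Int K$ very close to $y$, and let $v_1$ be its direction there. In all cases, the path from $y$ to $y_1$ uses only directions in $(0,\pi]$. In case (iv), properties (C1) and (C2) give $I\subset(\beta-\pi/2,\beta+\pi/2)$. Since $I$ has length greater than $\pi/2$, we have $\beta\in\Int I$, and we may assume that $v_1\in\Int I$.

\smallskip\noindent
\emph{Step 2: Three needles.} Write $I=[\alpha_1,\alpha_2]$. We have $2\alpha_1-\alpha_2<0<v_1\leq\pi<2\alpha_2-\alpha_1$. Hence, we can choose $u\in\Int I$ with $u\neq v_1$ such that the reflected direction
\[v_2=2u-v_1\]
also lies in $\Int I$. In case (iv), take $u$ slightly smaller than $v_1$, so that $v_2$ points away from the mirror on the side where the nearby rays are. Choose directions $u_1<v_2<u_2=u_1+\pi/2$ in $\Int I$, which is possible because $I$ has length greater than $\pi/2$. Extend the limit path from $y_1$ in direction $v_2$ to a point $y_2$, so close that the segment $(y_1,y_2]$ meets no mirror. Consider the segments
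\[N_0=y_1+[0,1]u,\qquad N_1=y_2+[0,1]u_1,\qquad N_2=y_2+[0,1]u_2.\]
By \eqref{eq:cone}, they lie in $\Int K$, except for the tip of $N_0$ in case (i).

We claim that the limit path meets $N_0$ only at $y_1$ and meets $N_1\cup N_2$ only at $y_2$. For the part from $x$ to $y$, this holds because that part lies in $\partial K$. For the part from $y$ to $y_1$, it holds because that part is seen from $y_1$ in directions in $(\pi,2\pi]$, whereas the three segments are seen in directions in $I$. For the part from $y_1$ to $y_2$, it holds because $v_2$ is transversal to $u$, $u_1$, and $u_2$.

\smallskip\noindent
\emph{Step 3: Perturbing the needles.} Choose a small $s>0$. Apply \cref{lem:corner} with the point $y_2$ and the directions $u_1,v_2,u_2$ to obtain $\mathcal C_\gamma$, $V$, and $c$. Let $\mathcal D$ be the following set of needles, all with length greater than $3s$ and direction close to $u$. In case (i), their tip is $y$. In the other cases, their tip is close to $y_1-su$. When $s$, $\gamma$, and the ranges defining $\mathcal D$ are small, all of these needles lie in $K$. The set $\mathcal D$ has some positive measure $c'$ under the first factor of $m_K$.

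We now choose the ranges defining $\mathcal D$ and the neighborhood $U$ so small that the following holds for all $N\in\mathcal D$ and all pairs in $\mathcal C_\gamma$. A ray entering along a lane $\mathsf a\in U$ stays close to the limit path, reflects off of $N$ near $y_1$, and then travels to the corner reflector, without further collisions, along a line $T_N\mathsf a\in V$. This is possible by Steps 1 and 2. To see that the pinned needle in case (i) really is hit, note that $u<v$. A ray that starts on $E$ at distance $t$ from $y$, with direction $\varphi$ close to $v$, meets $N_0$ at distance $t\sin\varphi/\sin(\varphi-u)$ from $y$, before it can leave $K$. This distance tends to $0$ as the lane tends to $(x,v)$.

For fixed $N$, the map $T_N$ is injective and preserves flux, and it does not depend on the pair in $\mathcal C_\gamma$. Suppose that $\mathsf a,\mathsf a'\in U$ and that the corner reflector sends $T_N\mathsf a$ to the reverse of $T_N\mathsf a'$. Then the ray from $\mathsf a$ goes on to retrace the ray from $\mathsf a'$, so $J_\nn\mathsf a=\mathsf a'$. For $A\subseteq U$ and $\mathsf a\in A$, \cref{lem:corner} therefore shows that the pairs for which $J_\nn\mathsf a\in A$ have measure at least $c\mu(T_NA)=c\mu(A)$. Integrating over $\mathsf a\in A$ and $N\in\mathcal D$ gives \eqref{eq:cage} with the constant $cc'$.
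\end{proof}

\section{Placing the Cages}\label{sec:placing}

We return to the random table. We first arrange that $\lambda$ can be taken as small as we wish. Enlarge $\Sc$ by an independent Poisson process $\NN'$ of intensity $\lambda\sigma$; the result is still a scaffold. For any $\lambda_1\in(0,\lambda)$, the process $\NN$ has the same law as the union of a thinning of $\NN'$ with an independent Poisson process of intensity $\lambda_1\sigma$. We count the former as walls and the latter as needles. Thus, we may lower $\lambda$ without changing either the enlarged scaffold or the law of the table. From now on, $\Sc$, $\WW$, and $\NN$ refer to these modified objects.

Let $n$ be a large integer, and call the points of $n\Lambda$ \dfn{sites}. Fix a closed fundamental parallelogram $Q$ of $\Lambda$ centered at the origin. The \dfn{cell} of a site $z$ is $Q_z=z+nQ$. Let $R$ be the diameter of a cell, and let $D_z$ be the open disc of radius $3R$ about $z$. Let $\Sc_z$ and $\NN_z$ consist of the members of $\Sc$ and $\NN$, respectively, that meet $D_z$. Partition the sites into finitely many \dfn{families} so that distinct sites in a family are more than $6R+1$ apart.

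We will declare some sites \dfn{open} and give each open site $z$ a polygon $K_z$. A \dfn{cluster} is a connected component of the union of the cells of the sites that are not open. Let $J_z$ be the scattering map of $K_z$ in the table $\WW\cup\NN$. Let $\GG_z$ be the $\sigma$-algebra generated by $\Sc$, $\WW$, $\NN\setminus\NN_z$, the set of open sites in the family of $z$, and the polygons of those sites.

\begin{proposition}\label{prop:placing}
For suitable $n$ and $\lambda$, and on an enlarged probability space, the open sites and their polygons can be chosen so that the following statements hold.
\begin{itemize}
\item[(a)] If $z$ is open, then $Q_z\subset\Int K_z$ and $K_z\subset D_z$, and every needle in $\NN_z$ lies in $K_z$.
\item[(b)] The probability that a given cell lies in a cluster with at least $k$ cells is at most $e^{-k}$.
\item[(c)] There is a $\delta>0$ such that, on the event that $z$ is open, every $\GG_z$-measurable random set $A$ of lanes of $K_z$ satisfies
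\[\EE[\mu(A\cap J_zA)\mid\GG_z]\geq\delta\mu(A)^2.\]
\end{itemize}
None of the constants depends on $\WW$.
\end{proposition}

\begin{proof}
We first look for a circle about $z$ that is good for $\Sc_z$ and has radius in $[R,2R]$. Call a point $x$ of a mirror \emph{shallow} if $R\leq|x-z|\leq2R$ and $|\langle x-z,\tau\rangle|\leq2$, where $\tau$ is the unit tangent at $x$. With finitely many exceptions, a circle that is not good contains a shallow point. For fixed $x\in Q$ and $\tau$, only $O(R)$ of the $\Lambda$-translates of $x$ satisfy these inequalities, uniformly in $x$ and $\tau$. By $\Lambda$-invariance, the shallow points have expected total length $O(R)$. At a shallow point, the derivative of $|x-z|$ along the mirror is at most $2/R$ in absolute value. Hence, the set of radii that are not good has expected measure $O(1)$, and a good circle exists with probability $1-O(1/R)$.

If there is no good circle, then $z$ is not open. Otherwise, take a cage for $\Sc_z$ from \cref{lem:existence}. Move each of its convex vertices to an independent uniform point in a disc around that vertex. Choose these discs so small that the result is always a cage $K$ with the same convex vertices and with $Q_z\subset\Int K$ and $K\subset D_z$. Let $\Pi$ be the law of $K$, which depends on $\Sc_z$.

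Averaging over $K$ spreads out the tips of the pinned needles, so the measure $\int m_K\,\Pi(\dd K)$ has a bounded density with respect to $\sigma^{\otimes3}$. On the event $|\NN_z|=3$, the law of $\NN_z$ is a positive multiple of the image of $\sigma^{\otimes 3}$. Therefore, for some $q=q(\Sc_z)>0$, the law of $\NN_z$ dominates the image of $q\int m_K\,\Pi(\dd K)$. Let $p_0=\PP[\NN_z=\emptyset]$. By disintegration, we can use an independent uniform random variable $U_z$ to define an event $H_z$, and a polygon $K_z$ on that event, as functions of $(\Sc_z,\NN_z,U_z)$, in such a way that
\begin{equation}\label{eq:splitting}
\PP[H_z,\ K_z\in\dd K,\ \NN_z\in\dd\nn\mid\Sc_z]=\Pi(\dd K)\,\big(p_0\mathbf{1}_\emptyset+q\,m_K\big)(\dd\nn).
\end{equation}
Here, $\mathbf 1_\emptyset$ is the unit mass at the empty collection, and triples are regarded as sets. Thus, $H_z$ occurs whenever $\NN_z$ is empty, and it occurs for some three-element collections that lie in $K_z$.

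Let $\kappa_z>0$ be the minimum, over the finitely many subcollections $\MM\subseteq\Sc_z$, of the best constant in \eqref{eq:cage} for $K_z$ and $\MM$. Writing $|m_{K_z}|$ for the total mass of $m_{K_z}$, set
\[\delta_z=\frac{q\,\kappa_z}{p_0+q\,|m_{K_z}|}>0.\]
We declare $z$ open if $H_z$ occurs and $\delta_z\geq\delta$. All of these choices can be made measurably, since the initial cage can be selected from a countable family and the best constant in \eqref{eq:cage} is an infimum over a countable family of sets. We make them in the same way at all sites. Statement (a) is then immediate.

The pair $(\NN_z,U_z)$ is independent of $\Sc$, $\WW$, $\NN\setminus\NN_z$, and the other variables $U_{z'}$. The latter data determine which other sites in the family of $z$ are open, along with their polygons. Also, $\delta_z$ is a function of $\Sc_z$ and $K_z$. It follows from \eqref{eq:splitting} that, when $z$ is open, the conditional law of $\NN_z$ given $\GG_z$ is proportional to $p_0\mathbf 1_\emptyset+q\,m_{K_z}$. Statement (c) now follows from \cref{prop:cage}.

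Once $R>L$, the open sites form a finitely dependent field whose range, measured in cells, is bounded independently of $n$. A connected union of $k$ cells thus contains at least $ck$ cells whose states are independent, and at most $C^k$ such unions contain a given cell. Hence, there is an $\eta>0$, independent of $n$ and $\lambda$, such that (b) holds if each site is open with probability at least $1-\eta$. To achieve this, first take $n$ so large that a good circle exists with probability at least $1-\eta/3$. Then take $\lambda$ so small that $p_0\geq1-\eta/3$. Finally, take $\delta$ so small that $\PP[H_z,\,\delta_z<\delta]\leq\eta/3$.
\end{proof}

\section{Bounding the Flux}\label{sec:flux}

\subsection{A Riccati Inequality}
Fix $a\geq1$. For $\rho\geq a$, let $f(\rho)=\EE[\Phi(a,\rho)]$, with the convention that $\Phi(a,a)=4\pi a$. The function $f$ is nonincreasing. The constants in this section do not depend on $a$ or on $\WW$.

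\begin{proposition}\label{prop:Riccati}
If $\rho\geq a$, $h\geq100R$, and $\rho'=\rho+h$, then
\[f(\rho)-f(\rho')\geq\frac{ch}{\rho'}\Big(f(\rho')-C(\rho')^3e^{-ch}\Big)_+^2.\]
\end{proposition}

We need two lemmas. A \dfn{shot} is a trajectory that starts from an outward lane of $C_a$ and is stopped when it returns to $C_a$ or reaches $C_{\rho'}$. We measure sets of shots by the flux of their initial lanes. Let $Z$ be the set of sites $z$ such that $D_z$ lies between $C_\rho$ and $C_{\rho'}$. Order $Z$ by distance from the origin, breaking ties in a fixed manner.

Given a shot and an open site $z\in Z$, let $\tau_z$ be the first time at which the shot meets $K_z$, with $\tau_z=\infty$ if it never does. We call $z$ a \dfn{record} of the shot if $\tau_z<\infty$ and $\tau_z\leq\tau_{z'}$ for every open $z'>z$ in $Z$. We call $z$ a \dfn{family record} if the same holds with $z'$ restricted to the family of $z$. Let $A_z$ be the set of lanes of $K_z$ used at time $\tau_z$ by the shots for which $z$ is a family record. If $z$ is not open, let $A_z=\emptyset$. The shots that have $z$ as a record have flux at most $\mu(A_z)$.

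\begin{lemma}\label{lem:loss}
We have $\sum_{z\in Z}\EE[\mu(A_z)^2]\leq C\big(f(\rho)-f(\rho')\big)$.
\end{lemma}

\begin{proof}
Fix a family $F$ and an open site $z\in F\cap Z$. Suppose that both $\mathsf a$ and $J_z\mathsf a$ belong to $A_z$. The shot that arrives along $\mathsf a$ passes through $K_z$ and then retraces the shot that arrives along $J_z\mathsf a$, all the way back to $C_a$. This shot reaches $C_\rho$ but not $C_{\rho'}$. Since the polygons in a family are disjoint, $z$ is the largest open site in $F\cap Z$ whose polygon it meets. Different sites of $F$ therefore give disjoint sets of shots, and
\[\sum_{\substack{z\in F\cap Z\\ z\text{ open}}}\mu(A_z\cap J_zA_z)\leq\Phi(a,\rho)-\Phi(a,\rho').\]
By \cref{prop:placing}(a), the trajectory of a shot before time $\tau_z$ does not depend on $\NN_z$. Hence, $A_z$ is $\GG_z$-measurable. Take expectations, apply \cref{prop:placing}(c), and sum over the finitely many families.
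\end{proof}

Let $w(z)$ be $4R$ plus the largest diameter of a cluster that meets $D_z$; if there is no such cluster, let $w(z)=4R$. Let $\mathtt G$ be the event that every cluster meeting the closed disc bounded by $C_{\rho'}$ has diameter less than $h/5$. \cref{prop:placing}(b) gives
\begin{equation}\label{eq:weights}
\EE[w(z)^2]\leq C\qquad\text{and}\qquad1-\PP[\mathtt G]\leq C(\rho')^2e^{-ch}.
\end{equation}

\begin{lemma}\label{lem:records}
On the event $\mathtt G$, the records $z$ of any shot that reaches $C_{\rho'}$ satisfy $\sum_z w(z)\geq h/4$.
\end{lemma}

\begin{proof}
Let $s\in[\rho+h/4,\rho+h/2]$. It suffices to find a record $z$ with $|z|-w(z)\leq s\leq|z|$, since the intervals $[|z|-w(z),|z|]$ then cover an interval of length $h/4$.

Let $T$ be the first time at which the shot reaches $C_{s+h/4}$, and let $\Omega=\{x:s+R\leq|x|\leq s+h/4\}$. If $Q_y$ meets $\Omega$, then $y\in Z$ and $|y|\geq s$. By time $T$, the shot has crossed $\Omega$, whose width exceeds $h/5$. That crossing cannot lie in a cluster, so it meets the cell of an open site. Consequently,
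\[\tau=\min\{\tau_y:y\in Z\text{ is open and }|y|\geq s\}\]
is at most $T$. Any site $z$ attaining this minimum is a record with $|z|\geq s$.

Since $Q_y\subset\Int K_y$ for open $y$, the shot visits no cell of an open site inside $\Omega$ up to time $\tau$. At time $\tau$, it is at a point $x\in D_z$. If $|x|\leq s+R$, then $|z|\leq s+4R$. Otherwise, the part of the shot between its last visit to $C_{s+R}$ and time $\tau$ lies in a single cluster. This cluster meets $D_z$ and has diameter at least $|x|-s-R\geq|z|-s-4R$. In both cases, $|z|-w(z)\leq s$.
\end{proof}

\begin{proof}[Proof of \cref{prop:Riccati}]
Integrating \cref{lem:records} over the shots that reach $C_{\rho'}$ shows that, on $\mathtt G$,
\[\frac h4\,\Phi(a,\rho')\leq\sum_{z\in Z}w(z)\mu(A_z).\]
We always have $\Phi(a,\rho')\leq4\pi\rho'$, and $|Z|\leq C\rho'h$. By \eqref{eq:weights}, the Cauchy--Schwarz inequality, and \cref{lem:loss},
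\begin{align*}
\frac h4\Big(f(\rho')-C(\rho')^3e^{-ch}\Big)&\leq\Big(\sum_{z\in Z}\EE[w(z)^2]\Big)^{1/2}\Big(\sum_{z\in Z}\EE[\mu(A_z)^2]\Big)^{1/2}\\
&\leq C(\rho'h)^{1/2}\big(f(\rho)-f(\rho')\big)^{1/2}.
\end{align*}
Take positive parts and square.
\end{proof}

\subsection{Proofs of the Main Results}

\begin{proof}[Proof of \cref{thm:flux}]
Since $\Phi(a,b)\leq2\pi b$ and $\log(b/a)\leq\log b$, we may assume that $b$ exceeds a large constant. Let
\[j_0=\big\lceil\max\{a^{1/2},b^{1/4}\}\big\rceil,\qquad j_1=\lfloor b^{1/2}\rfloor,\qquad f_j=f(j^2).\]
Because $a\geq 1$, $b\geq2a$, and $b$ is large, we have
\begin{equation}\label{eq:harmonic}
\sum_{j=j_0}^{j_1-1}\frac1{j+1}\geq\log\frac{j_1+1}{j_0+1}\geq\frac15\log(b/a).
\end{equation}
As $f(b)\leq f_{j_1}$, there is nothing to prove if $f_{j_1}\leq1/b$. Assume otherwise. For $j_0\leq j<j_1$, apply \cref{prop:Riccati} with $\rho=j^2$ and $h=2j+1$. Since $h\geq b^{1/4}$, the error term is at most $1/(2b)\leq f_{j+1}/2$. Hence,
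\[f_j-f_{j+1}\geq\frac{c}{j+1}f_{j+1}^2.\]
The numbers $f_j$ decrease and lie in $[1/b,2\pi b]$, so only $O(\log b)$ indices satisfy $f_{j+1}<f_j/2$. These indices contribute $O(b^{-1/4}\log b)$ to the sum in \eqref{eq:harmonic}, which is less than half of that sum. For every other index,
\[\frac1{f_{j+1}}-\frac1{f_j}=\frac{f_j-f_{j+1}}{f_jf_{j+1}}\geq\frac{c}{2(j+1)}.\]
Summing yields $1/f_{j_1}\geq(c/20)\log(b/a)$.
\end{proof}

\begin{proof}[Proof of \cref{cor:recurrent}]
The flux $\Phi(a,b)$ is nonincreasing in $b$. By \cref{thm:flux}, it almost surely tends to $0$ as $b\to\infty$, simultaneously for all positive integers $a$. Fix a table with this property. Then almost every outward lane of $C_a$ returns to $C_a$. The exceptional lanes sweep out a null set of states, so almost every trajectory starting inside $C_a$ visits the closed disc bounded by $C_a$ at arbitrarily large times.

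Let $Y$ be the set of states inside $C_{a+2}$ whose trajectories are inside $C_{a+2}$ at infinitely many positive integer times. Since light has unit speed, $Y$ contains almost every state inside $C_a$. The set $Y$ has finite volume, and the first-return map to $Y$ of the time-one map is injective and preserves volume. By the Poincar\'e recurrence theorem, almost every state of any measurable $B\subseteq Y$ returns to $B$ infinitely often. As $a$ was arbitrary, the flow is recurrent.
\end{proof}

\begin{proof}[Proof of \cref{cor:diffusive}]
Since $t\geq1$, we may assume that $r$ exceeds a large constant. Let $a=r/3$. A trajectory that starts inside $C_a$ and has $M_t\geq r$ reaches $C_{2a}$ by time $t$. Its last departure from $C_a$ before doing so uses one of the lanes counted by $\Phi(a,2a)$. The initial states of all such trajectories therefore have volume at most $t\,\Phi(a,2a)$. The disc bounded by $C_a$ contains at least $ca^2$ translates of the fundamental parallelogram by $\Lambda$, and the law of the table is $\Lambda$-invariant. Taking expectations gives
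\[ca^2\,\PP[M_t\geq r]\leq t\,\EE[\Phi(a,2a)]\leq Ct.\]
The moment bounds follow by integrating this tail bound and using $M_t\leq t$.
\end{proof}

\begin{proof}[Proof of \cref{cor:Harris}]
Apply \cref{cor:recurrent} to a countable base of open sets of states. Almost surely, almost every state returns to each of its neighborhoods at arbitrarily large times. By Fubini's theorem, almost every fixed state has this property almost surely. The law of $\NN$ is invariant under all rigid motions, and these act transitively on states, so every fixed state has the property almost surely. For the same reason, the law of $M_t$ does not depend on the initial state, and \cref{cor:diffusive} applies.
\end{proof}

\section{Concluding Remarks}\label{sec:conclusion}

The main remaining problem is to show that $X_t/\sqrt t$ converges to a nondegenerate Gaussian when the needles do not enclose the light. \cref{cor:Harris} shows that these random vectors are tight. A first step would be a lower bound on $\EE[\Phi(a,2a)]$ that is uniform in $a$. In terms of \cref{sec:flux}, this requires an upper bound on the flux that is turned back, and our method gives only a lower bound. It would also be interesting to remove the logarithm from the bound on $\EE[M_t^2]$.

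Our needles serve two purposes. They supply continuous parameters, and they can send a ray back in the opposite direction. The frozen billiard walk without needles has no continuous parameters. In type $\widetilde A_2$, it also cannot reverse a generic direction, because $-1$ does not belong to the finite Weyl group. We do not know whether that walk is recurrent in almost every direction. The second obstacle remains for Poisson needles whose orientations are restricted to the three directions of the triangular grid.

Finally, \cref{sec:flux} uses the dimension only to count sites. The geometry in \cref{sec:cages}, on the other hand, is planar, since a ray can clip a polyhedron anywhere along an edge. A version of \cref{prop:cage} in higher dimensions would be the main step toward a diffusive upper bound in every rank. In view of the dichotomy in \cite{DJM}, we expect sparse isotropic mirrors to give a transient flow in dimension at least $3$.

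\end{document}
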